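# Nonlinear Landau damping for the Coulomb–Hartree equation at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homogeneous electron gas in $\mathbb R^3$ is nonlinearly asymptotically stable for the Hartree equation with the unscreened Coulomb interaction, at every positive temperature and density. For small, smooth, localized perturbations, not necessarily neutral, the electric energy tends to zero and the density matrix scatters in Hilbert–Schmidt norm.

## 1. Introduction

Let $D=-i\nabla$ and $H_0=|D|^2/2$ on $\mathbb R^3$. In Hartree theory, an electron gas in a uniform neutralizing background obeys
$$
i\partial_t\gamma=[H_0+V,\gamma],\qquad \gamma=g(D)+Q,\qquad -\Delta V=\rho,\qquad \rho(t,x)=Q(t,x,x). \tag{1.1}
$$
We identify operators with their kernels and write $E=-\nabla V$. We assume:

**(H)** $g(p)=e^{-\Phi(|p|^2/2)}$, where $\Phi\in C^\infty([0,\infty))$, $\Phi'>0$, $\Phi'(e)\to\beta\in(0,\infty)$ as $e\to\infty$, and $\Phi^{(l)}$ is bounded for each $l\ge1$.

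This covers all positive-temperature Fermi–Dirac distributions, all Maxwellians, and the Bose–Einstein distributions with negative chemical potential. Put
$$\|Q\|_\Sigma=\sum_{|\alpha|+|\nu|\le20}\|(x,y)^\alpha\partial_{x,y}^\nu Q\|_{L^2(\mathbb R^6)}.$$

**Theorem.** *Assume (H). There is $\varepsilon_0>0$ such that, for every self-adjoint $Q_0$ with $\|Q_0\|_\Sigma\le\varepsilon\le\varepsilon_0$, equation (1.1) has a global solution with $Q(0)=Q_0$, unique in the class of §7.1. It satisfies*
$$
\sup_{t\ge0}\big(\|Q\|_{\rm HS}+\|E\|_{H^5}\big)+\|\langle x\rangle^{3/5}E\|_{L^2_tL^\infty_x}+\|\langle x\rangle^{-3/5}E\|_{L^2_{t,x}}\lesssim\varepsilon . \tag{1.2}
$$
*Moreover, there is a Hilbert–Schmidt operator $Q_+$ such that, as $t\to\infty$,*
$$
\|E(t)\|_{H^4}\to0,\qquad \|Q(t)-e^{-itH_0}Q_+e^{itH_0}\|_{\rm HS}\to0 . \tag{1.3}
$$

### Previous results

For short-range interactions $w$, asymptotic stability was proved by Lewin and Sabin [LS] in dimension two. Higher dimensions were treated by Chen, Hong and Pavlović [CHP], Collot and de Suzzoni [CS], and Hadama [H]. Borie, Hadama and Sabin [BHS] reached the optimal Sobolev and Schatten exponents for bounded continuous $\hat w$. You [Y] and Smith [S] obtained pointwise decay, in [S] uniformly in $\hbar$. These results need $\hat w$ bounded and the dielectric function bounded away from zero.

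Both conditions fail for the Coulomb interaction, which supports weakly damped waves called plasmons. Nguyen and You [NY1] constructed them and proved decay for the *linearized* equation. Further linear results are due to Bian, Grenier, Laflèche and Nguyen [BGLN] and, with exchange, to Dan [D]. Nonlinear asymptotics are known near vacuum, $g=0$ [NY2]. The nonlinear problem at positive density is called "a major open problem" in [BHS]. Its classical analogue has been solved for the special Poisson equilibrium [IPWW1, IN], whose waves are strongly damped.

The theorem settles the three-dimensional quantum problem at positive temperature. To my knowledge it is the first nonlinear asymptotic stability result for (1.1) with $g\ne0$. It does not cover zero temperature, and its constants are not uniform in the semiclassical limit.

### Method

We start from the key idea of Nguyen's work [N1] on the Vlasov–Klein–Gordon system: a wave whose phase velocity exceeds the particle speeds can be integrated in time along the particle motion. This separates an oscillating part from the particle momentum and, dually, improves the source radiated by the particles. Here the oscillating momentum is removed by the gauge (5.1), and the time integration is performed in Lemma 6.

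Unlike in [N1], every plasmon resonates with some particles of a thermal gas. Up to a small power, the amplitude $\sqrt g$ of those particles is the square root of the plasmon's damping rate. Lemma 4(b) gains a fixed power, which makes their contribution summable.

Several other ingredients are borrowed:

- The formulation through the propagator is from [LS], and the use of Hilbert–Schmidt kernel estimates is from [CHP].
- We work with square roots of densities, as in [CS, IPWW2].
- We derive the plasma oscillation from the moment equations, as in [N2].
- We use angular regularity to control quadratic interactions, as in [GLNW].

## 2. Notation

The scaling $\gamma\mapsto\lambda^4\gamma(\lambda^2t,\lambda x,\lambda y)$ preserves (1.1) and (H). So we assume $\int g\,d\bar p=1$, where $d\bar p=(2\pi)^{-3}dp$. Put $h=\sqrt g$, and write $g,h$ also for $g(D),h(D)$. Fix
$$c=\tfrac35,\qquad\delta=\tfrac1{40},\qquad\eta=10^{-3}.$$

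**Transforms.** Write $r=|k|$, $\theta=k/r$, $p_\pm=p\pm k/2$, $g_\pm=g(p_\pm)$ and $h_\pm=h(p_\pm)$. For a kernel $u$, let
$$\hat u(k,p)=\iint e^{-ip_+\cdot x+ip_-\cdot y}u(x,y)\,dx\,dy .$$
Then $[H_0,u]$ has transform $(p\cdot k)\hat u$, and $[V,h]$ has transform $(h_--h_+)\hat V(k)$.

The moments $\rho[u],j[u],\Pi[u]$ have Fourier transforms $\int(1,p,p\otimes p)\hat u\,d\bar p$. Equivalently, apply $\frac12(D_x-D_y)$ zero, one or two times and set $y=x$. A tilde denotes the space-time transform $\tilde f=\int e^{-zt}\hat f\,dt$, with $z=i\tau$ unless stated otherwise.

Let $\chi$ be a smooth, radial, nonincreasing cutoff, equal to $1$ for $r\le\frac12$ and $0$ for $r\ge1$. For dyadic $\kappa\le1$, let $\psi_\kappa(k)=\chi(k/\kappa)-\chi(2k/\kappa)$ and $P_\kappa=\psi_\kappa(D)$. The notation $r\sim\kappa$ means $\kappa/4\le r\le\kappa$.

**Norms.** For $n\ge1$ let $C_n=\{n-1\le|x|<n\}$. Let $|u|_n$ be the $L^2$ norm of a function on $C_n$, or of a kernel on $C_n\times\mathbb R^3$. On a time interval, define
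$$
\mathsf A=L^\infty_tL^2,\qquad \mathsf N=L^1_tL^2,\qquad \|f\|_{\mathsf L}=\|\langle x\rangle^{-c}f\|_{L^2_{t,x}},\qquad \|f\|_{\mathsf L'}=\|\langle x\rangle^{c}f\|_{L^2_{t,x}},
$$
$$
\|f\|_{\mathsf Y}=\big\|\sup_n n^{c-1}|f|_n\big\|_{L^2_t},\qquad
\|f\|_{\mathsf Y'}=\Big\|\sum_n n^{1-c}|f|_n\Big\|_{L^2_t},\qquad
\|f\|_{\mathsf Y_1}=\big\|\sup_n|f|_n\big\|_{L^2_t}.
$$
For kernels, $\mathsf L$ has weight $\langle x\rangle^{-c}+\langle y\rangle^{-c}$, and $\mathsf L'=\langle x\rangle^{-c}L^2+\langle y\rangle^{-c}L^2$ is its dual. We have $\mathsf Y'\subset L^2_{t,x}\subset\mathsf Y_1\subset\mathsf Y$. Spatial translations have polynomially bounded norms on all these spaces, so Schwartz convolutions are bounded on them.

If $\hat f$ is supported in $r\le\kappa$, then $|f|_n\lesssim\kappa^{1/2}\min(1,n\kappa)\|f\|_2$. This follows from Bernstein's inequality and $\|f\|^2_{L^2(|x|=s)}\le2\|f\|_2\|\nabla f\|_2$. Directly and by duality, we obtain
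$$
\|P_\kappa f\|_{\mathsf Y_1}\lesssim\kappa^{1/2}\|P_\kappa f\|_{L^2},\qquad \|\tilde f\|_{L^2(r\sim\kappa)}\lesssim\kappa^{3/2-c}\|f\|_{\mathsf Y'}. \tag{2.1}
$$

**Vector fields.** Let $\Omega=x\wedge\nabla_x$ on functions and $\Omega=x\wedge\nabla_x+y\wedge\nabla_y$ on kernels. For a norm $\mathsf X$, put
$$\|u\|_{\mathsf X^s}=\sum_{|\alpha|\le4,\ |\alpha|+|\nu|\le s}\|\partial^\nu\Omega^\alpha u\|_{\mathsf X}.$$
On kernels, $\partial$ includes both $\partial_x$ and $\partial_y$.

Let $Z$ range over the Euclidean generators. These are $\Omega,\nabla$ on functions and $\Omega,\nabla_x+\nabla_y$ on kernels. Put $\|u\|_{\mathsf X^\circ}=\sum_{|\alpha|\le4}\|Z^\alpha u\|_{\mathsf X}$. For functions, $\mathsf X^\circ=\mathsf X^4$.

A *product* will mean a product of two functions, a function of $x$ times a kernel, or a pairing $\int u(x,y)v(x,y)\,dy$.

**Lemma 1.** *The product estimates*
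$$
\begin{gathered}
\mathsf Y\cdot\mathsf A\subset\mathsf L',\qquad \mathsf Y\cdot\mathsf L\subset\mathsf N,\qquad \mathsf Y_1\cdot\langle x\rangle L^2\subset\mathsf N,\\
\mathsf A\cdot\mathsf L\subset\mathsf Y',\qquad \mathsf A\cdot\mathsf Y\subset\mathsf Y_1,\qquad \mathsf A\cdot\mathsf A\subset\mathsf A
\end{gathered}
$$
*hold if one factor is measured together with its derivatives $Z^\alpha$, $|\alpha|\le2$. They hold without extra derivatives if all spaces carry the superscript $\circ$, or all carry the superscript $5$. Only the weight in $x$ is involved in $\mathsf L$ and $\mathsf L'$.*

*Proof.* We have the Klainerman–Sobolev type bound
$$\sup_{x\in C_n}\|u(x,\cdot)\|_{L^2}\lesssim n^{-1}\sum_{|\alpha|\le2}|Z^\alpha u|_n, \tag{2.2}$$
and likewise for functions. For $n\ge2$, choose locally a smooth family of rotations $O(\theta)$ with $O(\theta)e_1=\theta$. Apply the Hilbert-valued embedding $H^2\subset L^\infty$ to
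$$(s,\theta)\mapsto u(s\theta,\,s\theta+O(\theta)\,\cdot\,).$$
Its derivatives are bounded combinations of the fields $Z$ applied to $u$. For $n=1$, use $x\mapsto u(x,x+\cdot)$.

Thus $|uv|_n\lesssim n^{-1}|u|_n\sum_{|\alpha|\le2}|Z^\alpha v|_n$, which gives each inclusion. In a Leibniz expansion of order at most five, one factor has order at most two, and we apply (2.2) to that factor. ∎

## 3. Plasmons

For a real potential $V$, set
$$
q=-i\int_0^te^{-i(t-s)p\cdot k}\hat V(s,k)\,ds,\qquad \hat Q^{\rm lin}=(g_--g_+)q,\qquad \hat R^{\rm lin}=(h_--h_+)q. \tag{3.1}
$$
Then $i\partial_tQ^{\rm lin}=[H_0,Q^{\rm lin}]+[V,g]$, and $R^{\rm lin}$ solves the same equation with $h$ in place of $g$.

Let $g_1(v)=(2\pi)^{-2}\int_{v^2/2}^\infty e^{-\Phi}$ be the one-dimensional marginal of $g$. Define, by continuity at $r=0$,
$$d_r(v)=\frac{g_1(v-r/2)-g_1(v+r/2)}r,\qquad \ell_r(s)=\frac{2\sin(rs/2)}r\,\hat g_1(s).$$
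Integrating (3.1) in $p$ shows that $V\mapsto-\Delta V-\rho[Q^{\rm lin}]$ is a causal convolution. Its symbol is $r^2\mathcal D(z,r)$, where
$$
\mathcal D=1+r^{-2}\mathcal L(z/r,r),\qquad \mathcal L(\zeta,r)=\int_0^\infty e^{-\zeta s}\ell_r(s)\,ds=\int_{\mathbb R}\frac{v\,d_r(v)}{\zeta^2+v^2}\,dv .
$$
Put
$$M=\frac1{(z+r)^2\mathcal D},\qquad \mathfrak d=1+z^2-z^2\mathcal D .$$

**Lemma 2.**

*(a) For each $\lambda>0$, $|\mathcal D|\gtrsim_\lambda1$ when $\operatorname{Re}z\ge0$ and $r\ge\lambda$.*

*(b) For $r\le1$ we have $|\mathfrak d|\lesssim\langle z/r\rangle^{-2}$. Also $|M(i\tau,r)|\lesssim\langle\tau\rangle^{-2}$ for $r\le1$ outside any fixed neighborhood of $(\tau,r)=(\pm1,0)$.*

*(c) Near $k=0$ there is a smooth radial function $\omega(k)=1+\frac32\vartheta r^2+O(r^4)$, with $\vartheta>0$, such that the following holds for a small dyadic $r_0$. On the window*
$$\mathcal B=\{\,\big||\tau|-1\big|\le2\eta,\ r\le r_0\},$$
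*the functions $\mathcal D$ and $\mathfrak d/r^2$ are smooth in $(\tau,k)$. With $\xi=|\tau|-\omega(k)$, they satisfy*
$$
|\operatorname{Re}\mathcal D|\approx|\xi|,\qquad|\partial_r\mathcal D|\approx r,\qquad|\operatorname{Im}\mathcal D|\gtrsim e^{-(1+5\eta)\beta/(2r^2)}. \tag{3.2}
$$

*Proof.* The function $d_r$ is odd and positive on $(0,\infty)$. If $\operatorname{Re}\zeta>0$, then either $\operatorname{Im}\zeta^2\ne0$ and $\operatorname{Im}\mathcal L\ne0$, or $\zeta>0$ and $\mathcal L>0$. On the imaginary axis, $\operatorname{Im}\mathcal L(iv,r)=-\pi d_r(v)$ and $\mathcal L(0,r)>0$. So $\mathcal L\notin(-\infty,0]$ for $\operatorname{Re}\zeta\ge0$ and $r\ge0$. Since $\mathcal D\to1$ as $r+|z|\to\infty$ with $r\ge\lambda$, (a) follows.

For $r\le1$, the functions $\ell_r$ are odd and uniformly Schwartz. Integration by parts gives
$$
\mathcal L=\sum_{l=1}^N\ell_r^{(2l-1)}(0)\,\zeta^{-2l}+\zeta^{-2N}\int_0^\infty e^{-\zeta s}\ell_r^{(2N)}\,ds. \tag{3.3}
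$$
The coefficients are polynomials in $r^2$. The first two are $1$ and $-3\vartheta-r^2/4$, where $\vartheta=\int v^2g_1$. This bounds $\mathfrak d=1-\zeta^2\mathcal L$.

Next, $M^{-1}=(z+r)^2+(1+\zeta)^2\mathcal L(\zeta,r)$. The last term is bounded above and below in modulus, and it tends to $1$ as $\zeta\to\infty$. Suppose $\langle\tau\rangle^{-2}M^{-1}\to0$ along a sequence. Then $\tau$ stays bounded, and $r\to0$ by (a). No subsequence has $\tau\to0$, so $\zeta\to\infty$ and $1-\tau^2\to0$. This proves (b).

For $|\tau|$ near $1$, each derivative in $(\tau,k)$ of the remainder in (3.3) costs at most $r^{-2}$. Since $N$ is arbitrary, $\mathcal D$ and $\mathfrak d/r^2$ are smooth, and
$$\mathcal D=1-\tau^{-2}-3\vartheta r^2\tau^{-4}+O(r^4).$$
The implicit function theorem for $\operatorname{Re}\mathcal D=0$ gives $\omega$, and the first two bounds in (3.2) follow. For $\tau>0$,
$$\operatorname{Im}\mathcal D=-\frac1{4\pi r^3}\int_{e_-}^{e_+}e^{-\Phi},\qquad e_\pm=\tfrac12(\tau/r\pm r/2)^2,\qquad e_+-e_-=\tau .$$
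The third bound follows from $\Phi(e)/e\to\beta$ and $(1+2\eta)^2<1+5\eta$. Negative $\tau$ is obtained by conjugation. ∎

We take $r_0$ so small that $\omega$ is uniformly convex on $r\le2r_0$. For $\kappa\le r_0$, put $\mathcal B_\kappa=\mathcal B\cap\{r\sim\kappa\}$.

**Lemma 3.** *Let $\|f\|_2=1$, with $\hat f$ supported in $r\sim\kappa\le r_0$. Let $u=e^{\pm it\omega(D)}f$. For $\Lambda\ge1$,*
$$
\int_{\mathbb R}\int_{|x|\le\Lambda}|u|^2\lesssim\kappa^{-2}\min\{\kappa\Lambda,(\kappa\Lambda)^3\}, \tag{3.4}
$$
$$
\int_{\mathbb R}\sup_{n\le\Lambda}|u|_n^2\,dt\lesssim\kappa^{-1/4}\Lambda^{3/4}. \tag{3.5}
$$

*Proof.* Rescale to $\kappa=1$. This replaces $\omega$ by $\kappa^{-2}(\omega(\kappa k)-1)$, which is uniformly smooth and uniformly convex on $r\le2$.

Split $\hat f$ into finitely many sectors, on each of which some $|\partial_i\omega|\gtrsim1$. Plancherel's theorem in $t$ and the two other coordinates $x'$ bounds $\sup_{x_i}\|u\|_{L^2_{t,x'}}$ for each piece. Hence $\int\int_{|x|\le\Lambda}|u|^2\lesssim\Lambda$. Applying this to derivatives gives $\|u\|_{L^2_tL^\infty(|x|\le1)}\lesssim1$. Scaling back proves (3.4).

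Still at unit frequency, we claim that
$$\int\sup_{\Lambda\le n\le2\Lambda}|u|_n^2\,dt\lesssim\Lambda^{3/4}. \tag{3.6}$$
We may assume $\Lambda$ is large. Put $L=\Lambda^{1/2}$, and let $K_t=e^{it\omega(D)}\psi(D)$ for a fixed $\psi\in C_c^\infty(r<2)$.

Between two parallel slabs of bounded width, $K_t$ has $L^2$ operator norm $O(\langle t\rangle^{-1/2})$. To see this, take the Fourier transform along the slabs and use van der Corput's lemma in the normal frequency. Also, the kernel of $K_t$ decays rapidly for $|x|\ge C\langle t\rangle$.

Partition space into cubes of side $L$, and let $n,n'\in[\Lambda,2\Lambda]$. If two cubes are within distance $CL$, their intersections with $C_n$ and $C_{n'}$ lie in parallel slabs of width $O(1+L^2/\Lambda)=O(1)$. Each cube has boundedly many such partners. For $|t|\le L$, the remaining pairs together contribute $O(L^{-1})$, by Young's inequality. Therefore
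$$\|1_{C_n}K_t1_{C_{n'}}\|\lesssim\langle t\rangle^{-1/2}\qquad(|t|\le L).$$

Let $I$ be an interval of length $L$, and let $s\in I$. Linearize the supremum in $n$ and apply $TT^*$. Since $\int_I\langle t-t'\rangle^{-1/2}dt'\lesssim L^{1/2}$, we get
$$\int_I\sup_{\Lambda\le n\le2\Lambda}|u|_n^2\,dt\lesssim L^{1/2}\|\langle x/\Lambda\rangle^{-1}u(s)\|_2^2 .$$
The weight can be inserted because the part of $u(s)$ in $|x|>4\Lambda$ is controlled by the rapid decay of the kernel. Average over $s\in I$, sum over intervals, and use (3.4). The result is $O(L^{-1/2}\Lambda)$, which is (3.6).

Apply (3.6) to $u$ and $\nabla u$, sum dyadically, and use the trace theorem. Together with the bound on the unit ball, this gives
$$\int\sup_{s\le\Lambda}\|u\|^2_{L^2(|x|=s)}\,dt\lesssim\Lambda^{3/4}\qquad\text{for all }\Lambda>0 .$$
On scaling back, the right side becomes $\kappa^{-1}(\kappa\Lambda)^{3/4}$. This implies (3.5). ∎

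## 4. Particle–plasmon interaction

For a symbol $m(k,p)$, define an operator from functions to kernels, and one from kernels to functions:
$$
\widehat{\mathcal K_mf}=m\int_{-\infty}^te^{-i(t-s)p\cdot k}\hat f(s,k)\,ds,\qquad
\widehat{\mathcal T_mF}=\int m\int_{-\infty}^te^{-i(t-s)p\cdot k}\hat F(s,k,p)\,ds\,d\bar p .
$$
They are first defined for inputs with compact time support and then extended by the estimates below. Everything in this section also holds, with the same proofs, for the advanced operators, in which the time integral is over $(t,\infty)$. The adjoint of the retarded $\mathcal K_m$ is the advanced $\mathcal T_{\bar m}$, and vice versa.

**Lemma 4.** *Suppose $\|m(k,\cdot)\|_{H^3_p}\le\mu(k)$.*

*(a) $\|\mathcal K_mf\|_{\mathsf L}\lesssim\|r^{c-1}\langle r\rangle^{1/2-c}\mu\tilde f\|_{L^2}$.*

*(b) If $\tilde f$ is supported in $\mathcal B_\kappa$, then $\|\mathcal K_mf\|_{\mathsf L}\lesssim\kappa^{-1/2}\||\xi|^{2\delta}\mu\tilde f\|_{L^2}$.*

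*(c) For any interval $I$, $\|m\int_Ie^{isp\cdot k}\hat f\,ds\|_{L^2_{k,p}}\lesssim\|r^{-1/2}\mu\hat f\|_{L^2(I\times\mathbb R^3)}$.*

*Proof.* For the weight in $x$, use $(k,p_-)$ as variables. The weight in $y$ is treated identically, with $(k,p_+)$. At fixed $p_-$, multiplication by $\langle x\rangle^{-2c}$ is convolution in $k$ with a Bessel kernel bounded by $C|k|^{2c-3}e^{-|k|/2}$.

Insert a factor $e^{-\varsigma(t-s)}$, $\varsigma>0$, in $\mathcal K_m$. Its multiplier is then
$$m\int_0^\infty e^{-s(\varsigma+i\tau+ir^2/2)}e^{-isp_-\cdot k}\,ds .$$
The product of $m$ at $k$ and $\bar m$ at $k'$ has $W^{3,1}_{p_-}$ norm $O(\mu(k)\mu(k'))$. So the $p_-$-integral of one multiplier against the conjugate of the other is bounded by
$$C\mu(k)\mu(k')\iint\langle sk-s'k'\rangle^{-3}\,ds\,ds'\lesssim\frac{\mu(k)\mu(k')}{|k\wedge k'|}.$$
By Plancherel's theorem and Fatou's lemma as $\varsigma\to0$,
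$$
\|\mathcal K_mf\|_{\mathsf L}^2\lesssim\iiint K(k,k')\,|\mu\tilde f|(\tau,k)\,|\mu\tilde f|(\tau,k')\,dk\,dk'\,d\tau,\qquad K=\frac{|k-k'|^{2c-3}e^{-|k-k'|/2}}{|k\wedge k'|}.
$$

Part (a) follows from Schur's test with the bound
$$r\int K(k,k')\,|k'|^{-1}dk'\lesssim r^{2c-2}\langle r\rangle^{1-2c}.$$
For $r\le1$, drop the exponential and scale. The resulting integral converges because $\frac12<c<1$. For $r\ge1$, the region $|k'|\le r/2$ is exponentially small. Elsewhere use $|k\wedge k'|=r|\theta\wedge(k-k')|$ and $2c-4>-3$.

For (b), integration over the direction of $k'$, with $r'=|k'|$, gives
$$\int_{S^2}K\,r'^2d\theta'\lesssim\int_0^\pi(|r-r'|+\kappa\alpha)^{2c-3}d\alpha\lesssim\kappa^{-1}|r-r'|^{-4/5}.$$
Put $\xi'=|\tau|-\omega(k')$. Since $|\partial_{r'}\xi'|\approx\kappa$ and $\frac45+4\delta<1$, we obtain $\int_{r'\sim\kappa}K|\xi'|^{-4\delta}dk'\lesssim\kappa^{-1}$. Schur's test with the weight $|\xi|^{-4\delta}$ proves (b).

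For (c), the trace theorem bounds the $L^2$ norm of $m(k,\cdot)$ on each plane by $C\mu(k)$. Apply Plancherel's theorem in the variable $p\cdot k$. ∎

We next define a norm for sources of plasmons. For a function $S$ on $\mathcal B_\kappa$, put
$$[S]=\operatorname*{ess\,sup}_{\xi,\pm}\big\|(1_{\mathcal B_\kappa}S)\big(\pm(\omega(k)+\xi),k\big)\big\|_{L^2_k}.$$
Let $\|S\|_\kappa$ be the infimum of those $\lambda$ for which $S=S_*+\sum_{\Lambda\ge1\text{ dyadic}}S_\Lambda$ with
$$
\||\mathcal D|^{-1/2-\delta}S_*\|_{L^2(\mathcal B_\kappa)}\le\lambda,\qquad [S_\Lambda]+\kappa\Lambda^{-1}[\partial_rS_\Lambda]\le\lambda\Lambda^{-\delta}.
$$
Here $\partial_r$ is taken at fixed $\tau$ and $\theta$. Multiplication by $\Psi$ is bounded for this norm whenever $|\Psi|+\kappa|\partial_r\Psi|\lesssim1$.

**Lemma 5.** *If such a $\Psi$ is smooth and supported in $\mathcal B_\kappa$, then*
$$\Big|\iint\frac{\Psi S\overline{S'}}{\mathcal D}\,d\tau\,dk\Big|\lesssim\log(2/\kappa)\,\|S\|_\kappa\|S'\|_\kappa .$$

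*Proof.* Normalize both norms to be one. Since $|\mathcal D|\gtrsim|\xi|$, we have $\||\mathcal D|^{-1/2+\delta}S\|_{L^2(\mathcal B_\kappa)}\lesssim1$, and likewise for $S'$. Cauchy–Schwarz therefore handles all terms containing $S_*$ or $S'_*$.

For a pair $S_\Lambda,S'_{\Lambda'}$, put $\xi_0=\kappa^2/\max(\Lambda,\Lambda')$ and split the integral with $\chi(\xi/\xi_0)$. The outer part is $O(\log(1/\xi_0)(\Lambda\Lambda')^{-\delta})$, by integrating first in $k$ at fixed $\xi$.

In the inner part, write
$$\frac1{\mathcal D}=\frac{\partial_r\log\mathcal D}{\partial_r\mathcal D}$$
and integrate by parts in $r$. The principal logarithm is smooth because $\operatorname{Im}\mathcal D\ne0$, and it is $O(|\log|\xi||)$. The factor $1/\partial_r\mathcal D$ is $O(\kappa^{-1})$. Wherever the derivative falls, it costs at most $C\kappa/\xi_0$. So the inner part is bounded by
$$C(\Lambda\Lambda')^{-\delta}\,\xi_0^{-1}\int_{|\xi|\le\xi_0}|\log|\xi||\,d\xi\lesssim\log(1/\xi_0)(\Lambda\Lambda')^{-\delta}.$$
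Sum over $\Lambda$ and $\Lambda'$. ∎

Call $m$ *thermal* if, for $r\le1$, all its derivatives in $(k,p)$ are $O(e^{-\beta'|p|^2/4})$ for every $\beta'<\beta$. By (H), any polynomial times a derivative of $h$ evaluated at $p+sk$, $|s|\le1$, is thermal.

**Lemma 6.** *For functions $f$, kernels $F$ and thermal $m$,*
$$
\|\tilde f\|_\kappa\lesssim\kappa^{-1/8}\|f\|_{\mathsf Y'},\qquad
\|\tilde f\|_\kappa\lesssim\kappa^{-17/40}\|f\|_{\mathsf L'},\qquad
\|\widetilde{\mathcal T_mF}\|_\kappa\lesssim\kappa^{-17/40}\|F\|_{\mathsf L'} .
$$

*Proof.* Let $f_\Lambda$ be the restriction of $f$ to the shells $C_n$ with $\Lambda\le n<2\Lambda$. The quantity $[\tilde f_\Lambda]$ is computed by testing $f_\Lambda$ against the waves of Lemma 3, multiplied by $e^{\pm it\xi}$. Hence
$$[\tilde f_\Lambda]\lesssim\kappa^{-1/8}\Lambda^{3/8+c-1}\|f\|_{\mathsf Y'}=\kappa^{-1/8}\Lambda^{-\delta}\|f\|_{\mathsf Y'},$$
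$$[\tilde f_\Lambda]\lesssim\kappa^{-1}(\kappa\Lambda)^{c-\delta}\Lambda^{-c}\|f\|_{\mathsf L'}=\kappa^{-17/40}\Lambda^{-\delta}\|f\|_{\mathsf L'}. \tag{4.1}$$
The derivative $\partial_r$ corresponds to multiplication by $x$ and costs $\Lambda$. This proves the first two claims. Estimate (4.1) also holds for Hilbert-valued $f$.

For the third claim, assume by symmetry that $F\in\langle x\rangle^{-c}L^2$. Split $m=m_1+m_2$ with a smooth cutoff in $r|p|$. Choose it so that $r|p|\le1-3\eta$ on the support of $m_1$, and $r|p|\ge1-4\eta$ on the support of $m_2$.

*Nonresonant particles.* On $\mathcal B_\kappa$ and the support of $m_1$, we have $|\tau+p\cdot k|\ge\eta$. The time integral can be performed:
$$\widetilde{\mathcal T_{m_1}F}=\int\frac{m_1\tilde F}{i(\tau+p\cdot k)}\,d\bar p .$$
In the variables $(k,p_-)$, $\tilde F$ is the space-time transform of the $L^2(d\bar p_-)$-valued function
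$$e^{-ip_-\cdot x}\int e^{ip_-\cdot y}F(t,x,y)\,dy,$$
whose norm is $\|F(t,x,\cdot)\|_2$. The symbol $m_1/(\tau+p\cdot k)$ and its $r$-derivative are bounded in $L^2_{p_-}$. So (4.1) gives the required pieces $S_\Lambda$.

*Resonant particles.* Put $S_*=\widetilde{\mathcal T_{m_2}F}$. Lemma 4 applies to $m_2$ with
$$\mu=Ce^{-(1-10\eta)\beta/(4r^2)}.$$
Since $(1+5\eta)(1-2\delta)<1-10\eta$, (3.2) gives $\mu\lesssim\kappa^{1/2}|\mathcal D|^{1/2-\delta}$ on $\mathcal B_\kappa$. The dual of Lemma 4(b) now yields
$$\||\mathcal D|^{-1/2-\delta}S_*\|_{L^2(\mathcal B_\kappa)}\lesssim\kappa^{1/2}\|\mu^{-1}|\xi|^{-2\delta}S_*\|_{L^2(\mathcal B_\kappa)}\lesssim\|F\|_{\mathsf L'} .\qquad∎$$

## 5. The linearized equation with sources

Let $V$ be real, with $\nabla V\in C([0,T];H^1)$, and write $V_0=V(0)$. Functions on $[0,T]$ are taken to vanish for $t<0$. Define
$$
\phi=\chi(D)\Big(te^{-t}V_0+2\int_0^t(t-s)e^{s-t}V(s)\,ds\Big),\qquad a=\nabla\phi,\qquad W=V-\partial_t\phi . \tag{5.1}
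$$
For dyadic $\lambda\le1$, define the localized energy
$$\mathcal E_\lambda(t)=\int\chi(k/\lambda)\Big(|\hat E|^2+\int(p\cdot k)(g_--g_+)|q|^2\,d\bar p\Big)dk .$$

Note that $p\cdot k=\frac12(|p_+|^2-|p_-|^2)$ and $\Phi'\approx1$. So for $p\cdot k\ge0$ we have $g_--g_+\approx g_-\min(1,p\cdot k)$, and similarly for $h$. By symmetry, for all $p$ and $k$,
$$
(h_--h_+)^2+\frac{(p\cdot k)^2}{\langle p\cdot k\rangle}(h_-+h_+)^2\lesssim(p\cdot k)(g_--g_+). \tag{5.2}
$$

**Proposition 7.** *Put $\rho^e=-\Delta V-\rho[Q^{\rm lin}]$. Suppose that on $[0,T]$*
$$
\partial_t\rho^e+\nabla\cdot j^e=0,\qquad\partial_tj^e+\nabla\cdot\Pi^e=0, \tag{5.3}
$$
$$(\rho^e,j^e,\Pi^e)=(\rho,j,\Pi)[hu+uh]+(\rho_*,j_*,\Pi_*),$$
*where $u(0)=0$ and*
$$i\partial_tu=[H_0,u]+F,\qquad F=F_0+\nabla_x\cdot F_1+\nabla_y\cdot F_2 .$$
*Write $(\rho_0,j_0)=(\rho^e,j^e)(0)$, and set*
$$
\sigma=\|\langle x\rangle(\rho_0,j_0)\|_{L^1}+\sum_i\|F_i\|_{\mathsf L'}+\|u\|_{L^\infty H^1}+\|(\nabla\rho_*,\,j_*,\,\chi(D/2)\Pi_*)\|_{\mathsf Y'} .
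$$
*Then the following hold uniformly in $T$, for dyadic $\kappa,\lambda\le1$ and thermal $m$.*

*(a) $\|(1-\chi(D/\lambda))V\|_{L^2H^{3/2}}\lesssim_\lambda\sigma$.*

*(b) $\|P_\kappa E\|_{\mathsf Y\cap\mathsf L}+\|\mathcal K_mP_\kappa E\|_{\mathsf L}\lesssim\kappa^{1/20}\sigma$.*

*(c) $W=W_1+\nabla\cdot b$, with $\|(W_1,\nabla W_1)\|_{\mathsf Y_1}+\sum_{l\le2}\|\nabla^lb\|_{\mathsf Y}\lesssim\sigma$. The decomposition is linear in the sources and covariant under Euclidean motions.*

*(d) $\mathcal E_\lambda(t)\lesssim\lambda^{1/20}\sigma^2+\iint_{r\le\lambda}\langle p\rangle|\hat u(t)|^2\,dk\,dp$.*

*Proof.* **Step 1: representation.** Extend $F_i,\rho_*,j_*,\Pi_*$ by zero for $t>T$, and extend $u$ by its equation. The moments of $hu+uh$ are then sums of terms $\mathcal T_mF_i$, with $m$ thermal.

Write $\equiv$ when the inverse time transforms agree for $t<T$. At fixed $k\neq0$, this relation is preserved by multipliers that are analytic and polynomially bounded in $\operatorname{Re}z>0$. By Lemma 2(a), these include $1/\mathcal D$. Put
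$$
s_0=\tilde\rho^e,\qquad s_1=-i\theta\cdot\tilde j^e+\frac{\hat\rho_0}r,\qquad s_2=-\theta\cdot\tilde\Pi^e\theta-\frac{i\theta\cdot\hat j_0}r+\frac{z\hat\rho_0}{r^2}.
$$
Then $r^2\mathcal D\tilde V\equiv s_0$, and (5.3) gives $s_l\equiv(z/r)^ls_0$. Expanding $(z+r)^3$, we find
$$
\tilde V\equiv\frac{s_0}{r^2\mathcal D}\equiv MS,\qquad S=\frac{(z+3r)s_2+3rs_1+rs_0}{z+r}. \tag{5.4}
$$

**Step 2: high frequencies.** The symbols in $\rho[hu+uh]$ satisfy $\mu\lesssim\langle r\rangle$. The dual of Lemma 4(a) and the inclusion $\mathsf Y'\subset L^2$ give
$$\|\langle r\rangle^{-1/2}s_0\|_{L^2(r\ge\lambda/2)}\lesssim_\lambda\sigma .$$
The first formula in (5.4) proves (a).

**Step 3: low frequencies outside the window.** For $r\le1$, write $S=S^0+S^1$, where $S^0$ contains the explicit initial-data terms. By the dual of Lemma 4(a) and (2.1),
$$
|S^0|\lesssim\sigma r^{-1}\langle z/r\rangle,\qquad\|S^1\|_{L^2(r\sim\kappa)}+\|\tilde\Pi^e\|_{L^2(r\sim\kappa)}\lesssim\kappa^{-2/5}\sigma . \tag{5.5}
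$$
Here $\rho_*$ contributes $\kappa^{-1}\kappa^{3/2-c}\sigma=\kappa^{-1/10}\sigma$.

Let $\Theta=\chi\big((|\tau|-1)/(2\eta)\big)\chi(2k/r_0)$. Lemma 2(b) and (5.5) give
$$\|\psi_\kappa(1-\Theta)kMS\|_{L^2}\lesssim\kappa^{1/2}\sigma .$$
This part of $P_\kappa E$ therefore satisfies (b). For the $\mathcal K_m$ term, Lemma 4(a) leaves the factor $\kappa^{1/10}$.

**Step 4: the window.** We claim that $\|S\|_\kappa\lesssim\kappa^{-1/2}\sigma$. For $S^1$, this follows from Lemma 6 and the identity $r\tilde\rho_*=-i\theta\cdot\widetilde{\nabla\rho_*}$. For $S^0$, we have $|S^0|+\kappa|\partial_rS^0|\lesssim\kappa^{-2}\sigma$ on $\mathcal B_\kappa$, so one piece with $\Lambda=1$ suffices.

Test $\psi_\kappa\Theta kMS$ against $f\in\mathsf Y'$, against $f\in\mathsf L'$, or against $\mathcal K_m^*F'$ with $F'\in\mathsf L'$. For unit norms, Lemmas 5 and 6 bound the result by
$$C\kappa\log(2/\kappa)\,\kappa^{-1/2}\kappa^{-17/40}\sigma\lesssim\kappa^{1/20}\sigma .$$
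This completes the proof of (b).

**Step 5: the potential $W$.** By (5.1),
$$
\tilde W\equiv(1-\chi)\tilde V+\chi\,\frac{(1+z^2)\tilde V-z\hat V_0}{(1+z)^2}
\equiv(1-\chi)\tilde V+\chi\,\frac{(s_2-z\hat V_0)+\mathfrak dMS}{(1+z)^2}. \tag{5.6}
$$
Define
$$\tilde b=-ik\,\frac{\Theta\,\mathfrak d\,MS}{r^2(1+z)^2}.$$
Since $\mathfrak d/r^2$ is smooth on $\mathcal B$, Step 4 bounds $b$ and its derivatives in $\mathsf Y$.

The remainder is $W_1$. Its first term in (5.6) is controlled by (a). In $s_2-z\hat V_0$, the term $z\hat\rho_0/r^2$ cancels. Also $|\mathfrak dS^0|\lesssim\sigma/r$. By (5.5), the other terms of $W_1$ therefore have $L^2$ norm $O(\kappa^{-2/5}\sigma)$ on $r\sim\kappa$. By (2.1), they are summable in $\mathsf Y_1$. This proves (c).

**Step 6: energy.** From $i\partial_tq=(p\cdot k)q+\hat V$ we get
$$\partial_t\int(p\cdot k)(g_--g_+)|q|^2d\bar p=-2\operatorname{Re}\Big(\overline{\hat V}\,\partial_t\widehat{\rho[Q^{\rm lin}]}\Big).$$
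Together with (5.3), this gives
$$\mathcal E_\lambda'=-2\operatorname{Re}\int\chi(k/\lambda)\,\overline{\hat E}\cdot\hat j^e\,dk .$$
We have $\mathcal E_\lambda(0)\lesssim\lambda\sigma^2$. By (b), the time integral of the $j_*$ term is $O(\lambda^{1/20}\sigma^2)$.

For the term $j[hu+uh]$, put $w=\sum_i\mathcal K_{m_i}\chi(D/\lambda)E_i$, with $m_i=(h_-+h_+)p_i$. Differentiating $\iint\overline{\hat w}\hat u$ shows that the relevant time integral equals
$$\iint\overline{\hat w(t)}\,\hat u(t)\,dk\,d\bar p+i\int_0^t\!\!\iint\overline{\hat w}\,\hat F\,dk\,d\bar p\,ds .$$
In the second term, move the derivatives in $F$ onto $w$. The symbols remain thermal, so (b) gives $O(\lambda^{1/20}\sigma^2)$.

Finally, $|\hat w|=\chi(k/\lambda)|p\cdot k|(h_-+h_+)|q|$. By (5.2), the first term is at most
$$C\,\mathcal E_\lambda(t)^{1/2}\Big(\iint_{r\le\lambda}\langle p\rangle|\hat u(t)|^2\Big)^{1/2}.$$
Absorbing $\mathcal E_\lambda(t)$ proves (d). ∎

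## 6. Particles in the oscillating field

We use the following classical smoothing estimates in $\mathbb R^3$. They are valid because $c>\frac12$, and they extend to Hilbert-valued functions; see [KY], [KPV] and [LP, Chapter 4].
$$
\|\langle x\rangle^{-1}e^{-itH_0}f\|_{L^2_{t,x}}+\|\langle x\rangle^{-c}|D|^{1/2}e^{-itH_0}f\|_{L^2_{t,x}}\lesssim\|f\|_2, \tag{6.1}
$$
$$
\Big\|\langle x\rangle^{-c}\nabla\int_0^te^{-i(t-s)H_0}f(s)\,ds\Big\|_{L^2_{t,x}}\lesssim\|\langle x\rangle^cf\|_{L^2_{t,x}}. \tag{6.2}
$$
Put $J_1=\langle x\rangle^{-1}$, $J_2=\langle x\rangle^{-c}\nabla\langle D\rangle^{-1}$ and $J=(J_1,J_2)$. For kernels, define
$$\|u\|_{\mathsf S}=\|u\|_{\mathsf A}+\|Ju\|_{L^2_{t,x,y}}+\|Ju^*\|_{L^2_{t,x,y}} .$$

The multipliers $\langle D\rangle^{-1}$ and $\nabla\langle D\rangle^{-1}$ are bounded on $\langle x\rangle^sL^2$ for $|s|\le1$. This has two consequences. First,
$$\|\langle x\rangle^{-c}\nabla_xu\|_{(L^2)^4}+\|\langle x\rangle^{-c}\nabla_xu^*\|_{(L^2)^4}\lesssim\|u\|_{\mathsf S^5}. \tag{6.3}$$
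Second, if $w$ and $\nabla_xw$ belong to $\langle x\rangle^{-c}L^2$, then $\nabla_x\cdot w\in J_2^*L^2$.

Let $U_V$ be the propagator of $H_0+V$, and set $U(t,s)=e^{i\phi(t)}U_V(t,s)e^{-i\phi(s)}$. Its generator is
$$H=\tfrac12(D-a)^2+W=H_0+\mathcal W .$$
If $W=W_1+\nabla\cdot b$, then
$$
\mathcal W=W'+(\nabla\cdot b')+ia\cdot\nabla,\qquad W'=W_1+\tfrac12|a|^2,\qquad b'=b+\tfrac i2a. \tag{6.4}
$$

**Lemma 8.** *Suppose that $\varepsilon_1=\|W'\|_{\mathsf Y_1^5}+\|(a,b')\|_{\mathsf Y^6}$ is sufficiently small. If $u\in C([0,T];(L^2)^5)$ solves $i\partial_tu=[H,u]+G$, then*
$$\|u\|_{\mathsf S^5}\lesssim\|u(0)\|_{(L^2)^5}+\|G\|_{\mathsf N^5}.$$

*Proof.* **Step 1: the one-sided equation.** By (2.2), there is $\varpi(t)$ with $\|\varpi\|_{L^2}\lesssim\varepsilon_1$ such that
$$\langle x\rangle|W'|+\langle x\rangle^c\,|(a,b',\nabla a,\nabla b')|\le\varpi(t).$$
Let $v$ be Hilbert-valued, with $i\partial_tv=Hv+f_0+J_2^*f_1$. Put $v_{\rm lo}=\langle D\rangle^{-2}v$ and $v_{\rm hi}=v-v_{\rm lo}$. Then
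$$
\mathcal Wv=W'v+(ia-b')\cdot\nabla v_{\rm lo}+\big(\nabla\cdot(b'-ia)\big)v_{\rm hi}+\nabla\cdot(b'v_{\rm lo}+iav_{\rm hi}). \tag{6.5}
$$
The first three terms have $\mathsf N$ norm $O(\varepsilon_1\|Jv\|_{L^2})$. The vector in the last term has norm $O(\varepsilon_1\|v\|_{\mathsf A})$ in $\langle x\rangle^{-c}L^2$.

Put $\mathcal I=\|v(0)\|_2+\|f_0\|_{\mathsf N}+\|f_1\|_{L^2}$. Estimates (6.1) and (6.2) give the first inequality below, and the self-adjointness of $H$ gives the second:
$$\|Jv\|_{L^2}\lesssim\mathcal I+\varepsilon_1(\|v\|_{\mathsf A}+\|Jv\|_{L^2}),\qquad \|v\|_{\mathsf A}^2\lesssim\mathcal I^2+\mathcal I(\|v\|_{\mathsf A}+\|Jv\|_{L^2}).$$
Hence $\|v\|_{\mathsf A}+\|Jv\|_{L^2}\lesssim\mathcal I$. The same argument applies from any initial time.

**Step 2: the two-sided equation.** Let $i\partial_tu=[H,u]+f$, with $f=f_0+J_2^*f_1$. Step 1, applied to $uU(t,0)$, bounds $\|u\|_{\mathsf A}+\|Ju\|_{L^2}$ by $C\mathcal I$.

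Step 1 also shows that
$$\Xi(t)=\int_t^TU(s,t)^*J^*JU(s,t)\,ds$$
is uniformly bounded on $L^2$. Conjugating by $U$, one computes
$$\frac d{dt}\operatorname{Tr}(u\Xi u^*)=-\|Ju^*\|_{\rm HS}^2+2\operatorname{Im}\operatorname{Tr}(f\Xi u^*).$$
The time integral of the last term is at most $C\|f_0\|_{\mathsf N}\|u\|_{\mathsf A}+C\|f_1\|_{L^2}\|Ju\|_{L^2}$. Thus $\|u\|_{\mathsf S}\lesssim\mathcal I$. By linearity and by taking adjoints, sources in $(J_2^*L^2)^*$, meaning adjoints of elements of $J_2^*L^2$, are allowed as well.

**Step 3: derivatives.** Apply $\Gamma=\partial^\nu\Omega^\alpha$, of order at most five, with $|\alpha|\le4$. The commutator terms arising from $\mathcal Wu$ have the forms
$$(\Gamma_1W')\,\Gamma_2u,\qquad(\Gamma_1a_i)\,\partial_{x_l}\Gamma_2u,\qquad(\partial_l\Gamma_1b_i')\,\Gamma_2u,$$
where $|\Gamma_2|\le4$ and $|\Gamma_1|+|\Gamma_2|\le5$. Write the last one as
$$\partial_{x_l}w-(\Gamma_1b'_i)\,\partial_{x_l}\Gamma_2u,\qquad w=(\Gamma_1b_i')\,\Gamma_2u .$$

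Apply Lemma 1 and (6.3). Put the two extra fields on the coefficient if $|\Gamma_1|\le2$, and on $u$ otherwise. Every term except $\partial_{x_l}w$ has $\mathsf N$ norm $O(\varepsilon_1\|u\|_{\mathsf S^5})$. The same bound holds for $w$ and $\nabla_xw$ in $\langle x\rangle^{-c}L^2$, so it holds for $\partial_{x_l}w$ in $J_2^*L^2$.

The terms from $u\mathcal W=(\mathcal Wu^*)^*$ are symmetric. Apply Step 2, sum over $\Gamma$, and absorb the $\varepsilon_1$ terms. ∎

## 7. Proof of the theorem

### 7.1. Local theory

Let $\mathcal X=(L^2(\mathbb R^6))^5$ in the notation of §2. Let $\mathcal V$ be the space of real $V$ with $Z^\alpha V\in\dot H^1\cap\dot H^2$ for $|\alpha|\le4$. A *solution* is a potential $V\in C([0,T];\mathcal V)$ such that $\gamma=U_V(t,0)\gamma(0)U_V(t,0)^*$ satisfies $-\Delta V=\rho[\gamma-g]$.

Let $\mathcal H=|x|^2-\Delta$, and factor
$$Q_0=B_1^0B_2^0,\qquad B_1^0=\varepsilon^{1/2}\mathcal H^{-5},\qquad B_2^0=\varepsilon^{-1/2}\mathcal H^5Q_0 .$$
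The operator $\mathcal H$ commutes with rotations, and $\mathcal H^{-5/2}$ is Hilbert–Schmidt. Hence $\|B_i^0\|_{\mathcal X}\lesssim\varepsilon^{1/2}$. The trace theorem gives
$$\sum_{|\alpha|\le4}\|\langle x\rangle Z^\alpha(\rho,j)[Q_0]\|_{L^1\cap L^2}+\|V_0\|_{\mathcal V}\lesssim\varepsilon .$$

For $V\in\mathcal V$, the derivatives in the definition of $\mathcal X$ put $V$ in $L^\infty$ up to order four, and in $L^3$ at order five. So multiplication by $V(x)$ or $V(y)$ is bounded on $\mathcal X$. Since $|h_--h_+|$ vanishes linearly at $k=0$, we also have $[V,h]\in(L^2)^6$.

Duhamel's formula now shows that $R_V=U_VhU_V^*-h$ and $U_VB_i^0U_V^*$ belong to $C([0,T];\mathcal X)$. For small $T$, they depend on $V$ with local Lipschitz constant $O(T)$. Moreover,
$$Q=hR_V+R_Vh+R_V^2+(U_VB_1^0U_V^*)(U_VB_2^0U_V^*).$$
By Cauchy–Schwarz in $p$ and Lemma 1, $\rho[Q]$ and $j[Q]$ lie in $C([0,T];(L^2)^4)$, with the same Lipschitz property. Therefore
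$$V\mapsto(1-\chi(D))(-\Delta)^{-1}\rho[Q]+\chi(D)\Big(V_0-(-\Delta)^{-1}\nabla\cdot\int_0^tj[Q]\,ds\Big)$$
is a contraction for small $T$. By the continuity equation, its fixed points are exactly the solutions. The equations for the kernels are linear once $V$ is given, so the solution continues as long as $\|V\|_{\mathcal V}$ stays bounded.

Taking moments of (1.1), and using $\rho=\nabla\cdot E$ and $\nabla\wedge E=0$, gives
$$
\partial_t\rho+\nabla\cdot j[Q]=0,\qquad\partial_tj[Q]+\nabla\cdot\big(\Pi[Q]-E\otimes E+\tfrac12|E|^2I\big)=E. \tag{7.1}
$$
The moments of $Q^{\rm lin}$ satisfy the same equations without the terms quadratic in $E$. Hence (5.3) holds with
$$j^e=j[Q-Q^{\rm lin}],\qquad\Pi^e=\Pi[Q-Q^{\rm lin}]-E\otimes E+\tfrac12|E|^2I .$$

### 7.2. The bootstrap

On $[0,T]$, define
$$
X(T)=\|E\|_{\mathsf Y^4\cap\mathsf L^4\cap\mathsf A^4}+\|\rho\|_{\mathsf A^4}+\|R^{\rm lin}\|_{\mathsf L^6\cap\mathsf A^\circ}+\inf_{W=W_1+\nabla\cdot b}\big(\|W_1\|_{\mathsf Y_1^5}+\|b\|_{\mathsf Y^6}\big).
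$$
By (7.1), $\chi(D)(1+\partial_t^2)V$ is continuous in $(L^2)^4$, and $\chi(D)\partial_tV(0)\in(L^2)^4$. The first formula in (5.6) then gives $W\in C([0,T];(L^2)^5)$. So $X$ is finite and continuous; for the infimum, extend a decomposition in time by taking $b=0$. Also $X(0+)\lesssim\varepsilon$.

We prove that, whenever $X=X(T)$ is sufficiently small,
$$X\lesssim\varepsilon+X^2. \tag{7.2}$$

**The gauge.** By (5.1), $a$ has Fourier support in $r\le1$. It has norm $O(X)$ in $\mathsf Y^s\cap\mathsf L^s\cap\mathsf A^s$ for each fixed $s$. Using $\mathsf A\cdot\mathsf Y\subset\mathsf Y_1$, we see that Lemma 8 applies with $\varepsilon_1\lesssim X$.

Write $U=U(t,0)$ and set
$$R=UhU^*-h,\qquad B_i=UB_i^0U^*,\qquad Q_3=R^2+B_1B_2 .$$
Since $\phi(0)=0$,
$$Q':=e^{i\phi}\gamma e^{-i\phi}-g=hR+Rh+Q_3 . \tag{7.3}$$

Split $R=R_1+R_2$, where $R_1=R^{\rm lin}+i[\phi,h]$. The kernel of $[\phi,h]$ is
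$$\check h(x-y)\,(x-y)\cdot\int_0^1a\big(y+s(x-y)\big)\,ds, \tag{7.4}$$
and $\check h$ is Schwartz. Hence $\|R_1\|_{\mathsf L^6\cap\mathsf A^\circ}\lesssim X$.

**The nonlinear part of the state.** Since $i[H_0,\phi]=\frac12(a\cdot D+D\cdot a)$, we have
$$i\partial_tR_1=[H_0,R_1]+[\mathcal W-\tfrac12|a|^2,h].$$
Consequently $R_2(0)=0$ and
$$i\partial_tR_2=[H,R_2]+G=[H_0,R_2]+F,$$
$$G=[\mathcal W,R_1]+\tfrac12[|a|^2,h],\qquad F=[\mathcal W,R]+\tfrac12[|a|^2,h].$$
The rule $\mathsf Y\cdot\mathsf L\subset\mathsf N$ gives $\|G\|_{\mathsf N^5}\lesssim X^2$. Lemma 8 then yields
$$\|R_2\|_{\mathsf S^5}\lesssim X^2,\qquad\|B_i\|_{\mathsf S^5}\lesssim\varepsilon^{1/2}. \tag{7.5}$$

Next, write
$$\mathcal WR=\big(W'+\nabla\cdot(b'-ia)\big)R+\nabla_x\cdot(iaR),$$
and take adjoints for $R\mathcal W$. The rule $\mathsf Y\cdot\mathsf A\subset\mathsf L'$ shows that $F$ has the form required in Proposition 7, with $\|F_i\|_{(\mathsf L')^\circ}\lesssim X^2$.

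**The remaining sources.** Applying $\frac12(D_x-D_y)$ to (7.3) gives
$$j[Q]=j[Q']-(1+\rho)a,\qquad\Pi[Q]=\Pi[Q']-a\otimes j[Q']-j[Q']\otimes a+(1+\rho)\,a\otimes a .$$
Also $hR_1+R_1h=Q^{\rm lin}+i[\phi,g]$, and the three moments of $i[\phi,g]$ are $0,a,0$. So Proposition 7 applies with $u=R_2$ and
$$\rho_*=\rho[Q_3],\qquad j_*=j[Q_3]-\rho a,$$
$$\Pi_*=\Pi[Q_3]-a\otimes j[Q']-j[Q']\otimes a+(1+\rho)\,a\otimes a-E\otimes E+\tfrac12|E|^2I .$$
We claim that
$$\|(\nabla\rho_*,\,j_*,\,\chi(D/2)\Pi_*)\|_{(\mathsf Y')^4}\lesssim\varepsilon+X^2 . \tag{7.6}$$
Every term is estimated by the rule $\mathsf A\cdot\mathsf L\subset\mathsf Y'$, as follows.

- The functions $\nabla\rho[Q_3]$ and $j[Q_3]$ are sums of pairings of two of $R_1,R_2,B_1,B_2^*$ (one of them conjugated), with one $x$-derivative. Put the differentiated factor in the weighted space, using (6.3) or $R_1\in\mathsf L^6$. Put the other in $\mathsf A^\circ$.
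- The pairings in $\Pi[Q_3]$ have two derivatives. We may redistribute them modulo derivatives of pairings of the preceding type, and $\chi(D/2)\nabla$ is bounded on $\mathsf Y'$. If a factor is $R_1$, put both derivatives on it. Otherwise put one on each factor and use (7.5).
- The terms $\rho a$, $a\otimes a$, $E\otimes E$ and $|E|^2$ are immediate. So are $\rho\,a\otimes a$ and $a\otimes j[Q_3]$, because $\mathsf Y'\subset\mathsf L$.
- In $\chi(D/2)(a\otimes j[hR+Rh])$, only the frequencies $r\le3$ of the second factor matter. By Cauchy–Schwarz in $p$, that part is bounded in $\mathsf A^4$ by $C\|R\|_{\mathsf A^\circ}$.

This proves (7.6).

**Closing the estimate.** The identities in Proposition 7 are linear and covariant under Euclidean motions. We may therefore apply it to each $Z^\alpha V$, $|\alpha|\le4$, using Lie derivatives for vectors and tensors. In each case $\sigma\lesssim\varepsilon+X^2$.

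Parts (a) and (b) bound $E$ in $\mathsf Y^4\cap\mathsf L^4$, and part (c) bounds the $W$ term of $X$.

At low frequencies, write
$$h_--h_+=-k\cdot\int_{-1/2}^{1/2}\nabla h(p+sk)\,ds .$$
The low-frequency part of $\partial^\nu\Omega^\alpha R^{\rm lin}$ is then a sum of terms $\mathcal K_m\chi(D)\partial_i\Omega^\alpha V$ with $m$ thermal. Part (b) bounds it in $\mathsf L$. At high frequencies, Lemma 4(a) requires $\Omega^\alpha V\in L^2H^{|\nu|-1/2}$. Part (a) supplies this whenever $|\nu|+|\alpha|\le6$. So $\|R^{\rm lin}\|_{\mathsf L^6}\lesssim\varepsilon+X^2$.

Part (d) and (5.2) bound the low-frequency parts of $E$ and $R^{\rm lin}$ in $\mathsf A^\circ$. Lemma 4(c) and part (a) bound the rest of $R^{\rm lin}$. By (5.1), (7.4) and (7.5), it follows that $\|R\|_{\mathsf A^\circ}\lesssim\varepsilon+X^2$. Finally, (7.3) and Lemma 1 give $\|\rho\|_{\mathsf A^4}\lesssim\varepsilon+X^2$. This also controls the high frequencies of $E$ in $\mathsf A^4$.

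This proves (7.2). By continuity, $X(T)\lesssim\varepsilon$ throughout the interval of existence. In particular $\|V\|_{\mathcal V}$ stays bounded, so the solution is global.

The function $\phi$ has bounded Fourier support, so $\|\phi\|_\infty\lesssim\|a\|_2$. Arguing as in (7.4), we get
$$\|Q(t)-Q'(t)\|_{\rm HS}\lesssim\|a(t)\|_2\big(1+\|Q'(t)\|_{\rm HS}\big). \tag{7.7}$$
Together with (2.2) and (7.3), this proves (1.2).

### 7.3. Damping and scattering

Say that a kernel $u(t)$ *scatters* if $e^{itH_0}u(t)e^{-itH_0}$ converges in Hilbert–Schmidt norm.

Consider $R_2,B_1,B_2$ as solutions of the free equation with sources. By (6.5), (7.5) and the bound on $G$, each source is a sum of an element of $\mathsf N$, an element of $J_2^*L^2$, and the adjoint of such an element, on $[0,\infty)$. By the dual of (6.1), the Duhamel integrals converge. So these three kernels scatter.

In particular, the family $\{|\hat R_2(t)|\}_{t\ge0}$ is precompact in $L^2$. The family $\langle p\rangle\hat R_2(t)$ is bounded in $L^2$. Proposition 7(d) and Cauchy–Schwarz give
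$$\lim_{\lambda\to0}\ \sup_{t\ge0}\mathcal E_\lambda(t)=0. \tag{7.8}$$
By Proposition 7(a) and Lemma 4(c), the part of $R^{\rm lin}$ in $r\ge\lambda/2$ scatters for each $\lambda$. By (5.2) and (7.8), the remaining part is uniformly small. Hence $R^{\rm lin}$ scatters.

Next we show $\|E(t)\|_2\to0$, by considering three frequency ranges.

- On $r\le\lambda/2$, the field is uniformly small by (7.8).
- On $r\ge1/\lambda$, its norm is at most $\lambda\|\rho(t)\|_2$.
- On the remaining annulus, $E\in L^2_{t,x}$ by Proposition 7(a). The estimates of §7.2 put $j[Q]$ in $L^\infty_tL^2+L^2_{t,x}$ at these frequencies. By (7.1), this part of $E$ is uniformly continuous in time with values in $L^2$. It therefore tends to zero.

Interpolation with the $H^5$ bound gives $\|E(t)\|_{H^4}\to0$.

By (5.1), $\|a(t)\|_2\to0$. So $[\phi,h]\to0$ in Hilbert–Schmidt norm by (7.4), and $R=R^{\rm lin}+i[\phi,h]+R_2$ scatters. Then $Q'$ scatters by (7.3), and $Q$ scatters by (7.7). This proves (1.3). ∎
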